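# The number of closed ideals of operators on $C[0,1]$, $\ell_\infty$, $L_1$ and $\ell_1\oplus c_0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the algebras of bounded operators on $C[0,1]$, $L_1$ and $\ell_1\oplus c_0$ each have exactly $2^{\mathfrak c}$ closed ideals of strictly singular operators. The lower bound also holds for $C(K)$ whenever $K$ is not scattered, and so for $\ell_\infty$. On $L_1$ we also find $2^{\mathfrak c}$ closed ideals in each of the two gaps adjacent to the Dunford–Pettis ideal. Under the continuum hypothesis, the algebra of operators on $\ell_\infty$ has exactly $2^{2^{\mathfrak c}}$ closed ideals.

## 1. Introduction

Let $\mathcal B(X)$ be the algebra of bounded operators on a real or complex Banach space $X$. Ideals are two-sided. An ideal is *small* if it consists of strictly singular operators, and *large* otherwise. If $X$ is separable, then $\mathcal B(X)$ has at most $2^{\mathfrak c}$ closed ideals.

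### Previous results

Johnson and Schechtman [JS] proved that this bound is attained for $L_p$, $1<p\ne2<\infty$. Freeman, Schlumprecht and Zsák [FSZ] proved it for $\ell_p\oplus\ell_q$ and $\ell_q\oplus c_0$, $1\le p<q<\infty$. For the remaining classical spaces, the best results I know are the following.

* Johnson, Pisier and Schechtman [JPS] constructed $\mathfrak c$ small closed ideals for each of $L_1=L_1[0,1]$, $C[0,1]$ and $\ell_\infty$. They asked whether $\mathcal B(L_1)$ has more than $\mathfrak c$ closed ideals, and whether it has more than three proper large ones.
* Nasseri [N] found a fourth proper large closed ideal in $\mathcal B(L_1)$. He also reports that Acuaviva has announced $2^{\mathfrak c}$ closed ideals in $\mathcal B(L_1)$, with details deferred. These come from constructions related to Acuaviva's complemented subspaces of $L_1$.
* Sirotkin and Wallis [SW] constructed an uncountable chain of closed ideals in $\mathcal B(\ell_1\oplus c_0)$.

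### New results

**Theorem A.** *If the compact Hausdorff space $K$ is not scattered, then $\mathcal B(C(K))$ has at least $2^{\mathfrak c}$ small closed ideals. In particular, $\mathcal B(C[0,1])$ has exactly $2^{\mathfrak c}$ closed ideals, and $\mathcal B(\ell_\infty)$ has at least $2^{\mathfrak c}$.*

The hypothesis is necessary. For scattered $K$, strictly singular operators on $C(K)$ are weakly compact, hence compact because $C(K)^*=\ell_1(K)$.

The classical closed ideals of $\mathcal B(L_1)$ form a chain
$$\mathcal K\subset\mathcal S\subset\mathcal R\subset\mathcal D\subset\mathcal M .$$
These are the compact, strictly singular, representable and Dunford–Pettis operators, and the largest proper ideal. No closed ideal lies strictly between $\mathcal S$ and $\mathcal R$; see [JPS, §1]. We show that the other three gaps are as large as possible.

**Theorem B.** *There are exactly $2^{\mathfrak c}$ closed ideals of $\mathcal B(L_1)$*

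1. *between $\mathcal K$ and $\mathcal S$;*
2. *between $\mathcal D$ and $\mathcal M$;*
3. *between $\mathcal R$ and $\mathcal D$.*

**Theorem C.** *If $X$ contains a copy of $c_0$ and a complemented copy of $\ell_1$, then $\mathcal B(X)$ has at least $2^{\mathfrak c}$ small closed ideals. In particular, $\mathcal B(\ell_1\oplus c_0)$ has exactly $2^{\mathfrak c}$ closed ideals.*

**Theorem D.** *Assume the continuum hypothesis (CH). Then $\mathcal B(\ell_\infty)$ has exactly $2^{2^{\mathfrak c}}$ closed ideals.*

Theorems A–C are proved in ZFC. I do not know whether CH can be removed from Theorem D.

I know Acuaviva's announcement only through [N], and I claim no priority for the total number of closed ideals in $\mathcal B(L_1)$. His work may overlap with parts 2 and 3 of Theorem B. However, ideals generated by projections of infinite rank are never small, and $\mathcal B(\ell_\infty)$ has no proper large ideal.

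### Method

Our blocks resemble those of Laustsen and Smith [LS, Construction 6.2 and Lemma 6.3], who build on [MP], [JS] and [FSZ]. In their construction the $m$th block has Schreier covering number at least $m$. The earlier blocks are too short to imitate it, and the later blocks look like a single Schreier set at its scale. An almost disjoint family then produces $2^{\mathfrak c}$ ideals.

We use the same counting argument, with blocks that are complicated as a whole but trivial at all earlier scales. For $L_1$ and $C(K)$ we use very large sets of characters whose small subsets are independent. For $\ell_1\oplus c_0$ we use expanders whose small subgraphs are forests.

## 2. Two general lemmas

The first lemma is the Johnson–Schechtman argument, in the form with functionals used in [FSZ].

**Lemma 2.1.** *Let $\mathcal J$ be a closed ideal of $\mathcal B(X)$, let $T_N\in\mathcal B(X)$ for $N\subseteq\mathbb N$, and let $(\Psi_m)$ be a bounded sequence in $\mathcal B(X)^*$. Suppose that, for some $\delta>0$:*

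* *(a) $\Psi_m(S)\to0$ for every $S\in\mathcal J$;*
* *(b) $|\Psi_m(T_N)|\ge\delta$ whenever $m\in N$;*
* *(c) $\Psi_m(AT_NB)\to0$ as $m\to\infty$ outside $N$, for all $N$ and all $A,B\in\mathcal B(X)$.*

*Then there are $2^{\mathfrak c}$ proper closed ideals, each generated by $\mathcal J$ and some of the $T_N$.*

*Proof.* Let $\mathcal A$ be a family of $\mathfrak c$ infinite subsets of $\mathbb N$ with pairwise finite intersections. For $\mathcal F\subsetneq\mathcal A$, let $\mathcal J_{\mathcal F}$ be the closed ideal generated by $\mathcal J$ and $\{T_N:N\in\mathcal F\}$.

If $M\in\mathcal A\setminus\mathcal F$, the closed subspace $\{S:\lim_{m\in M}\Psi_m(S)=0\}$ contains $\mathcal J_{\mathcal F}$, by (a) and (c). By (b), it does not contain $T_M$. So the ideals $\mathcal J_{\mathcal F}$ are proper and distinct. ∎

Now consider $L_1$ of a probability space, and write $\langle f,g\rangle=\int fg$. A positive operator $P$ *dominates* $S$ if $|Sf|\le P|f|$ for all $f$. Every $S\in\mathcal B(L_1)$ is dominated by its modulus $|S|$, a positive operator of the same norm.

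Call $A\in\mathcal B(L_1)$ *tame* if it is also bounded on $L_\infty$. By interpolation, a tame operator satisfies
$$\|A\|_*:=\sup_{1\le q\le\infty}\|A\|_{L_q\to L_q}<\infty .$$
For any $A\in\mathcal B(L_1)$ and $t>0$, the truncation $A_t=1_{\{|A|1\le t\}}A$ is tame. A similar truncation is used in [JPS].

Call a linear functional $\Psi$ on $\mathcal B(L_1)$ *admissible* if $|\Psi(S)|\le\|P1\|_1$ whenever $P$ dominates $S$. Such a functional has norm at most one.

**Lemma 2.2.** *If $X=L_1$ and every $\Psi_m$ is admissible, it suffices to check (c) for tame $A$ and $B$.*

*Proof.* The operator $ATB-A_tTB_t=AT(B-B_t)+(A-A_t)TB_t$ is dominated by
$$P_t=|A||T|\,1_{\{|B|1>t\}}|B|+1_{\{|A|1>t\}}|A||T||B| .$$
By dominated convergence, $\|P_t1\|_1\to0$ as $t\to\infty$. Hence $\Psi_m(A_tTB_t)\to\Psi_m(ATB)$ uniformly in $m$. ∎

## 3. Reed–Muller blocks

Put $s_0=1$ and $q_0=2$. Recursively, put $k_n=nq_{n-1}$. For an integer $l_n>k_n+1$, let $G_n$ be the additive group of polynomial functions $\mathbb F_2^{l_n}\to\mathbb F_2$ of degree at most $k_n$. Put $q_n=2\dim G_n$ and $s_n=|G_1|\cdots|G_n|$. Since $\dim G_n\le(l_n+1)^{k_n}$, we can choose $l_n$ so large that
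$$n^2s_{n-1}q_n^{\,n}\le2^{l_n}.\tag{1}$$
The sequence $(k_n)$ is strictly increasing.

Let $G=\prod_nG_n$, with Haar probability $\lambda$. Then $L_1(G)$ is isometric to $L_1$. We regard functions on $G_n$ as functions on $G$. For $y\in G_m$, let $[y]\subset G$ be the set of points whose $m$th coordinate is $y$.

Let $V_n$ consist of the characters
$$\gamma_x(p)=(-1)^{p(x)}\qquad(x\in\mathbb F_2^{l_n},\ p\in G_n).$$
Given at most $k_n+1$ distinct points, a product of at most $k_n$ affine functions equals $1$ at the first point and $0$ at the others. Therefore
$$\prod_{x\in E}\gamma_x\ne1\qquad\text{whenever }1\le|E|\le k_n+1.\tag{2}$$
In particular, $|V_n|=2^{l_n}$. Put $V_N=\bigcup_{n\in N}V_n$ and $V=V_{\mathbb N}$.

The set $V_n$ separates the points of $G_n$, so it generates the dual group. For a character $\chi$ of $G_n$, let $|\chi|$ be the least number of members of $V_n$ with product $\chi$. Every character of $G$ is a finite product $\prod\chi_n$ of characters of the $G_n$. Let $Y_{m,r}$ be the closed span in $L_2(G)$ of those satisfying
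$$\chi_m=1\qquad\text{and}\qquad\sum_{n>m}|\chi_n|\le r .$$

The next lemma says that the other blocks cannot imitate $V_m$. Its first step is a moment comparison, as in [BGH]. Its second step is a variant of [JPS, Lemma 2.1].

**Lemma 3.1.** *Let $A$ be tame and $m\ge r$. If $f_\gamma\in Y_{m,r}$ and $\|f_\gamma\|_2\le1$ for $\gamma\in V_m$, then*
$$\frac1{|V_m|}\sum_{\gamma\in V_m}|\langle Af_\gamma,\gamma\rangle|\le\frac{\sqrt2\,\|A\|_*}{m}.$$

*Proof.* Put $q=q_m$ and $W=\bigcup_{n>m}V_n$. By (2), a polynomial of degree at most $k_{m+1}$ in the members of $W$ has the same mean as the corresponding polynomial in independent random signs. If $g$ has degree at most $r$, this applies to $|g|^2$ and $|g|^q$, because $q$ is even and $rq\le k_{m+1}$. Bonami's inequality [Bo] states that $\|g\|_q\le(q-1)^{r/2}\|g\|_2$ for polynomials of degree at most $r$ in independent signs. It therefore holds for $g$.

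A finite combination $f$ of the characters spanning $Y_{m,r}$ is an orthogonal sum $\sum_\chi\chi g_\chi$. Here $\chi$ runs over the $s_{m-1}$ characters of $G_1\times\dots\times G_{m-1}$, and each $g_\chi$ is as above. By Cauchy–Schwarz and (1),
$$\|f\|_q\le(s_{m-1}q^r)^{1/2}\|f\|_2\le\frac{|V_m|^{1/2}}m\|f\|_2 .\tag{3}$$
This extends to all $f\in Y_{m,r}$.

Multiplying by unimodular scalars, we may assume that $\langle Af_\gamma,\gamma\rangle\ge0$. For $y\in G_m$, put $F_y=|V_m|^{-1}\sum_\gamma\gamma(y)f_\gamma$. Orthogonality of the characters gives
$$\frac1{|G_m|}\sum_y\|F_y\|_2^2\le\frac1{|V_m|}.$$
So by (3), the average of $\|F_y\|_q$ over $y$ is at most $1/m$. Since $\gamma=\sum_y\gamma(y)1_{[y]}$, Hölder's inequality gives
$$\frac1{|V_m|}\sum_\gamma\langle Af_\gamma,\gamma\rangle=\sum_y\langle AF_y,1_{[y]}\rangle\le\|A\|_*|G_m|^{1/q-1}\sum_y\|F_y\|_q\le\frac{\|A\|_*|G_m|^{1/q}}m .$$
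Finally, $|G_m|^{1/q}=\sqrt2$. ∎

**Corollary 3.2.** *For every $A\in\mathcal B(L_1(G))$,*
$$\omega_m(A):=\frac1{|V_m|}\sum_{\gamma\in V_m}\ \sup_{w\in V\setminus V_m}|\langle Aw,\gamma\rangle|\longrightarrow0 .$$

*Proof.* We have $V\setminus V_m\subset Y_{m,1}$, and each character takes values $\pm1$. Thus
$$\omega_m(A)\le\frac{\sqrt2\,\|A_t\|_*}m+\int_{\{|A|1>t\}}|A|1\,d\lambda .$$
Let $m\to\infty$, and then $t\to\infty$. ∎

## 4. Small ideals on $L_1$ and $C(K)$

Define a contraction $J_N:\ell_1(V)\to L_1(G)$ by $J_Ne_w=w$ for $w\in V_N$, and $J_Ne_w=0$ otherwise. If $m\notin N$ and the vectors $b_\gamma\in\ell_1(V)$ have norm at most $C$, then
$$\frac1{|V_m|}\sum_{\gamma\in V_m}|\langle AJ_Nb_\gamma,\gamma\rangle|\le C\,\omega_m(A).\tag{4}$$

**Proof of Theorem B(1).** Choose contractions $R:\ell_1(V)\to L_1(G)$ and $Q:L_1(G)\to\ell_1(V)$ with $QR=I$. Put
$$T_N=J_NQ,\qquad\Psi_m(S)=\frac1{|V_m|}\sum_{\gamma\in V_m}\langle SRe_\gamma,\gamma\rangle .$$
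Each $T_N$ factors through the inclusion $\ell_1\to\ell_2$, so it is strictly singular.

Apply Lemma 2.1 with $\mathcal J=\mathcal K$. Condition (a) holds because Fourier coefficients tend to zero uniformly on compact subsets of $L_1(G)$. For $m\in N$ we have $\Psi_m(T_N)=1$. For $m\notin N$, inequality (4) gives $|\Psi_m(AT_NB)|\le\|B\|\omega_m(A)$, which tends to zero. ∎

**Proof of Theorem A.** Since $K$ is not scattered, it carries an atomless Radon probability $\sigma$ [PS]. Hence there is a measurable map $\rho:K\to G$ with $\rho_*\sigma=\lambda$.

Define $j:L_1(G)\to C(K)^*$ by $jf=(f\circ\rho)\sigma$. For $\tau\in C(K)^*$, let $\tau_a$ be its absolutely continuous part with respect to $\sigma$, and put $\Pi\tau=d(\rho_*\tau_a)/d\lambda$. Then $j$ and $\Pi:C(K)^*\to L_1(G)$ are linear contractions, and $\Pi j=I$.

Define $F_N:C(K)\to c_0(V)$ by
$$F_Nf=\Big(1_{V_N}(w)\int f\cdot(w\circ\rho)\,d\sigma\Big)_{w\in V}.$$
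By Bessel's inequality, $F_N$ factors through the inclusion $\ell_2\to c_0$, so it is strictly singular. Its adjoint is $jJ_N$.

Since $K$ is infinite, there are disjointly supported functions $u_\gamma\in C(K)$ and points $z_\gamma\in K$, for $\gamma\in V$, with $u_\gamma(z_\gamma)=\|u_\gamma\|=1$. The isometry $U:c_0(V)\to C(K)$ given by $Ue_\gamma=u_\gamma$ satisfies $U^*\delta_{z_\gamma}=e_\gamma$. Put
$$T_N=UF_N,\qquad\Psi_m(S)=\frac1{|V_m|}\sum_{\gamma\in V_m}\langle\Pi S^*\delta_{z_\gamma},\gamma\rangle .$$
Then $\|\Psi_m\|\le1$, and $\Psi_m(T_N)=1$ for $m\in N$. For $A,B\in\mathcal B(C(K))$,
$$\Pi(AT_NB)^*\delta_{z_\gamma}=(\Pi B^*j)\,J_N\,(U^*A^*\delta_{z_\gamma}).$$
So for $m\notin N$, inequality (4) gives $|\Psi_m(AT_NB)|\le\|A\|\,\omega_m(\Pi B^*j)$, which tends to zero. Apply Lemma 2.1 with $\mathcal J=\{0\}$.

The particular cases follow by taking $K=[0,1]$ and $K=\beta\mathbb N$. ∎

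## 5. Large ideals on $L_1$

### Above the Dunford–Pettis ideal

We use the "short code" noise operator of Barak et al. [BGH]. Its spectrum is controlled by the following theorem of Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman.

**Theorem** [BKS, Theorem 1]. *There is an absolute constant $\varepsilon_1>0$ with the following property. Let $d<l$ and $f:\mathbb F_2^l\to\mathbb F_2$. Let $\delta_d(f)$ be the least proportion of points at which $f$ differs from a polynomial of degree at most $d$. If $H$ is a uniformly random affine subspace of dimension $d+1$, then*
$$\mathbb P\Big(\sum_{x\in H}f(x)=1\Big)\ge\min\{2^d\delta_d(f),\varepsilon_1\}.$$

**Lemma 5.1.** *There is a probability $\mu_n$ on $G_n$ such that $\hat\mu_n(\gamma)=e^{-2}$ for $\gamma\in V_n$ and, for every character $\chi$ of $G_n$,*
$$0\le\hat\mu_n(\chi)\le\exp\big(-\min\{|\chi|,2^{k_n+1}\varepsilon_1\}\big).$$

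*Proof.* Write $k=k_n$, $l=l_n$ and $d=l-k-1$. A random affine subspace $H$ of dimension $d+1$ has codimension $k$, so $1_H\in G_n$. Let $\mu_n$ be the law of a sum of independent copies of $1_H$, where the number of summands is Poisson with mean $2^k$. Then
$$\hat\mu_n(\chi)=\exp\big(-2^{k+1}\,\mathbb P(\chi(1_H)=-1)\big).$$
For $\chi=\gamma_x$, the probability is $\mathbb P(x\in H)=2^{-k}$.

In general, write $\chi(p)=(-1)^{\sum_xf(x)p(x)}$. If $\deg g\le d$ and $p\in G_n$, then $\deg(gp)<l$, so $\sum_xg(x)p(x)=0$. Thus $f+g$ also represents $\chi$, and so it is nonzero at $|\chi|$ or more points. Hence $2^d\delta_d(f)\ge2^{-k-1}|\chi|$, and the quoted theorem gives the bound. ∎

**Proof of Theorem B(2).** Let $T_N$ be convolution on $G$ by the product measure whose $n$th factor is $\mu_n$ for $n\in N$ and is uniform otherwise. The functionals
$$\Psi_m(S)=\frac1{|V_m|}\sum_{\gamma\in V_m}\langle S\gamma,\gamma\rangle$$
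are admissible. Any sequence of distinct characters is weakly null in $L_1(G)$, so (a) holds for $\mathcal J=\mathcal D$. For $m\in N$ we have $\Psi_m(T_N)=e^{-2}$.

To check (c), let $A,B$ be tame and fix $r$. Take $m\notin N$ so large that $m\ge r$ and $2^{k_m}\varepsilon_1\ge r$. The operator $T_N$ is diagonal with respect to the characters. Its eigenvalue at $\prod\chi_n$ is zero if $\chi_m\ne1$. By Lemma 5.1, the eigenvalue is at most $e^{-r}$ if $\sum_{n>m}|\chi_n|>r$.

Consequently $T_NB\gamma=f_\gamma+g_\gamma$, where $f_\gamma\in Y_{m,r}$, $\|f_\gamma\|_2\le\|B\|_*$ and $\|g_\gamma\|_2\le e^{-r}\|B\|_*$. Lemma 3.1 gives
$$|\Psi_m(AT_NB)|\le\|A\|_*\|B\|_*\big(\sqrt2/m+e^{-r}\big).$$
Let $m\to\infty$, and then $r\to\infty$. Lemmas 2.2 and 2.1 give $2^{\mathfrak c}$ proper closed ideals containing $\mathcal D$. Being proper, they lie in $\mathcal M$. ∎

### Below the Dunford–Pettis ideal

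**Proof of Theorem B(3).** Here we use different groups, $G_n=\{-1,1\}^{d_n}$, with uniform measures $\lambda_n$. We keep the notation $G$, $s_n$ and $[y]$. Recursively, put $a_n=1/(2ns_{n-1})$ and choose $d_n\ge8n^2s_{n-1}/a_n^2$.

Let $\mu_n$ be the law of $d_n$ independent signs with mean $a_n$. Let $E_n\subset G_n$ be the set where the average of the coordinates exceeds $a_n/2$. Chebyshev's inequality gives
$$\mu_n(E_n)\ge\tfrac12,\qquad\lambda_n(E_n)\le\frac1{n^2s_{n-1}}.$$
Define $T_N$ from these $\mu_n$ as in the preceding proof. Let $\mathbb E_m$ be the conditional expectation onto the first $m$ factors. Inspecting eigenvalues gives
$$\|T_N(I-\mathbb E_m)\|_{L_2\to L_2}\le a_{m+1}.$$
So $T_N$ is compact on $L_2$. Weakly compact subsets of $L_1$ are uniformly approximable by bounded subsets of $L_2$, and therefore $T_N\in\mathcal D$.

The functionals
$$\Psi_m(S)=\sum_{x,y\in G_m,\ xy\in E_m}\langle S1_{[x]},1_{[y]}\rangle$$
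are admissible. A representable operator $S$ has a kernel in $L_1(G\times G)$, and $\Psi_m(S)$ is the integral of that kernel over a set of measure $\lambda_m(E_m)$. So (a) holds for $\mathcal J=\mathcal R$. For $m\in N$ we have $\Psi_m(T_N)=\mu_m(E_m)\ge1/2$.

The functions $|G_m|^{1/2}1_{[x]}$ are orthonormal. Applying Cauchy–Schwarz to the matrix of $S$ in this system gives
$$|\Psi_m(S)|\le\lambda_m(E_m)^{1/2}\min\{\operatorname{rank}S,|G_m|\}^{1/2}\,\|S\|_{L_2\to L_2}.$$
If $m\notin N$, then $T_N\mathbb E_m$ has rank at most $s_{m-1}$. Split $T_N=T_N\mathbb E_m+T_N(I-\mathbb E_m)$. For tame $A,B$ we obtain
$$|\Psi_m(AT_NB)|\le\|A\|_*\|B\|_*\Big(\frac1m+|G_m|^{1/2}a_{m+1}\Big)\le\frac{2\|A\|_*\|B\|_*}m .$$
Apply Lemmas 2.2 and 2.1. ∎

## 6. Proof of Theorem C

We use the Ramanujan graphs of Lubotzky, Phillips and Sarnak [LPS]. For every prime $p\equiv1\pmod4$, there are finite $(p+1)$-regular graphs of arbitrarily large girth whose adjacency matrices have norm at most $2\sqrt p$ on the orthogonal complement of the constants.

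Put $d_0=1$ and $v_0=2$. Recursively choose such graphs $\Gamma_m$, on disjoint vertex sets $\Omega_m$ of size $v_m$, with degrees $d_m$ satisfying
$$d_m\ge m^2(1+d_{m-1})^2,\qquad\operatorname{girth}\Gamma_m>2v_{m-1}.$$
Both $(d_m)$ and $(v_m)$ increase. There are no triangles, so $v_m\ge2d_m$. Let $H_m$ be the adjacency matrix of $\Gamma_m$, and put
$$\psi_m(x,y)=\frac1{v_m}\Big(\frac{H_m(x,y)}{d_m}-\frac1{v_m}\Big)\qquad(x,y\in\Omega_m).$$
Then
$$\sum_{x,y}|\psi_m(x,y)|\le2,\qquad\sum_{x,y}\psi_m(x,y)H_m(x,y)\ge\frac12,\qquad\|\psi_m\|_{\ell_2\to\ell_2}\le\frac2{v_m\sqrt{d_m}}.\tag{5}$$

Let $\Omega=\bigcup\Omega_n$. Let $\Gamma_N$ be the graph on $\Omega$ whose edges are those of the $\Gamma_n$ with $n\in N$. Its adjacency matrix defines a contraction $H_N:\ell_1(\Omega)\to c_0(\Omega)$. Like every operator from $\ell_1$ to $c_0$, it is strictly singular.

Choose $R:\ell_1(\Omega)\to X$ and $Q:X\to\ell_1(\Omega)$ with $QR=I$, and an isomorphic embedding $U:c_0(\Omega)\to X$. By Hahn–Banach, there is a bounded family $\varphi_x\in X^*$ with $U^*\varphi_x=e_x$. Put
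$$T_N=UH_NQ,\qquad\Psi_m(S)=\sum_{x,y\in\Omega_m}\psi_m(x,y)\,\varphi_x(SRe_y).$$
By (5), the sequence $(\Psi_m)$ is bounded and satisfies (b). We take $\mathcal J=\{0\}$, so only (c) remains.

Let $m\notin N$. We have
$$\Psi_m(AT_NB)=\sum_{x,y}\psi_m(x,y)\langle H_Nb_y,a_x\rangle ,$$
where $a_x=U^*A^*\varphi_x$ and $b_y=QBRe_y$ have $\ell_1$-norm at most some $C$ independent of $m$. The modulus of this sum is continuous and convex in each $a_x$ and each $b_y$ separately. Hence it is at most $C^2$ times the supremum of
$$\Big|\sum_{x,y}\psi_m(x,y)\,\alpha_x\beta_y\,H_N(f(x),g(y))\Big|\tag{6}$$
over unimodular scalars $\alpha_x,\beta_y$ and maps $f,g:\Omega_m\to\Omega$.

The set $Z=f(\Omega_m)\cup g(\Omega_m)$ has at most $2v_m$ points. Consider the subgraph of $\Gamma_N$ induced on $Z$:

* in the blocks before $m$, its degrees are at most $d_{m-1}$;
* in block $m$, it has no edges;
* in the blocks after $m$, it is a forest, by the girth condition.

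We can therefore orient its edges so that each $u\in Z$ has a set $O(u)$ of at most $d_{m-1}$ out-neighbours. In the forest, orient each tree towards a root.

In $\ell_2(Z)\oplus_2\ell_2(Z)$, put $\xi_u=(1_{O(u)},e_u)$ and $\eta_u=(e_u,1_{O(u)})$. Then $H_N(u,v)=\langle\xi_u,\eta_v\rangle$ for $u,v\in Z$, and all these vectors have squared norm at most $1+d_{m-1}$. By (5), the quantity (6) is at most
$$\|\psi_m\|_{\ell_2\to\ell_2}\Big(\sum_x\|\xi_{f(x)}\|^2\Big)^{1/2}\Big(\sum_y\|\eta_{g(y)}\|^2\Big)^{1/2}\le\frac{2(1+d_{m-1})}{\sqrt{d_m}}\le\frac2m .$$
This proves (c), and Lemma 2.1 completes the proof. ∎

## 7. Proof of Theorem D

Since $|\mathcal B(\ell_\infty)|\le\mathfrak c^{\mathfrak c}=2^{\mathfrak c}$, only the lower bound needs proof. We replace the $\mathfrak c$ almost disjoint sets by $2^{\mathfrak c}$ measures.

Identify $\ell_\infty^*$ with the Radon measures on $\beta\mathbb N$. For $A\subseteq\mathbb N$, write $\nu(A)$ for $\nu(\overline A)$. Maps $\mathbb N\to\mathbb N$ are extended continuously to $\beta\mathbb N$.

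Call a probability $\nu$ *selective* if it vanishes on finite subsets of $\mathbb N$ and has the following property. For every decreasing sequence $(A_n)$ of subsets of $\mathbb N$, there is $D\subseteq\mathbb N$ such that
$$\nu(D)\ge\inf_n\nu(A_n),\qquad m\in A_n\ \text{ whenever }n<m\text{ both lie in }D.\tag{7}$$
This imitates the definition of a selective ultrafilter. For a related CH construction of measures, see Talagrand [T].

Let $\mathcal A_0$ be the algebra generated by the finite sets and the residue classes modulo powers of $2$. Let $\nu_0$ be natural density on $\mathcal A_0$. Define $r_i(n)=\pm1$ according to the $i$th binary digit of $n$. The sequence $(r_i)$ is orthonormal for every probability extending $\nu_0$.

**Lemma 7.1 (CH).** *There are $2^{\mathfrak c}$ mutually singular selective probabilities extending $\nu_0$.*

*Proof.* Suppose that a finitely additive probability $\nu$ extends $\nu_0$ to a countable algebra $\mathcal A$. Let $(A_n)$ be decreasing. After extending $\nu$, we may assume that every $A_n$ lies in $\mathcal A$. Put $c=\inf\nu(A_n)$, and write $\mathcal A$ as an increasing union of finite algebras $\mathcal A^k$.

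Choose $1=n_0<n_1<\cdots$ at random, as follows. At step $k$, pick an atom of the algebra generated by $\mathcal A^k$ and $A_{n_{k-1}}$, with probability equal to its $\nu$-measure. This atom is infinite. Let $n_k$ be its first element above $n_{k-1}$.

By the strong law for bounded martingale differences, the following hold almost surely, both among the even $k$ and among the odd $k$:

* for every $E\in\mathcal A$, the set $\{k:n_k\in E\}$ has density $\nu(E)$;
* the set $\{k:n_k\in A_{n_{k-1}}\}$ has lower density at least $c$.

Fix such a sequence. Put $D=\{n_k:k\ge1,\ n_k\in A_{n_{k-1}}\}$ and $H=\{n_{2k}:k\ge1\}$. Take cluster points of the empirical measures of $(n_{2k})$ and of $(n_{2k+1})$. They give two extensions of $\nu$ to the countable algebra generated by $\mathcal A$, $D$ and $H$. Both satisfy (7), and they give $H$ measure $1$ and $0$ respectively.

By CH, list all decreasing sequences in order type $\omega_1$. Starting from $\nu_0$, iterate this splitting along the binary tree of height $\omega_1$, taking unions at limit stages. Constant sequences are on the list, so each branch defines a measure on all subsets of $\mathbb N$. The $2^{\omega_1}=2^{\mathfrak c}$ branches give the required family. ∎

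Write $\nu\to\nu'$ if $\pi_*\nu\not\perp\nu'$ for some $\pi:\mathbb N\to\mathbb N$.

**Lemma 7.2 (CH).** *There is a family $\mathcal N$ of $2^{\mathfrak c}$ selective probabilities extending $\nu_0$ such that $\nu\not\to\nu'$ for all distinct $\nu,\nu'\in\mathcal N$.*

*Proof.* We first show that the relation is symmetric on selective probabilities. Suppose that $\pi_*\nu\not\perp\nu'$. Since $\nu'$ is carried by $\beta\mathbb N\setminus\mathbb N$, the set $F=\pi^{-1}(\beta\mathbb N\setminus\mathbb N)$ satisfies $\pi_*(\nu|_F)\not\perp\nu'$.

Put $A_n=\{m:\pi(m)>\max_{j\le n}\pi(j)\}$. Then $F=\bigcap\overline{A_n}$. Take $D$ as in (7). The map $\pi$ is injective on $D$, each $D\setminus A_n$ is finite, and $\nu(D)\ge\nu(F)$. Hence $\nu|_{\overline D}=\nu|_F$.

Choose $\rho:\mathbb N\to\mathbb N$ with $\rho\pi$ equal to the identity on $D$. It maps a nonzero common positive minorant of $\pi_*(\nu|_{\overline D})$ and $\nu'$ to one of $\nu$ and $\rho_*\nu'$. So $\nu'\to\nu$.

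Now consider the family from Lemma 7.1. Each $\pi_*\nu$ is singular to all but countably many of its members, and there are $\mathfrak c$ maps $\pi$. So each member is related to at most $\mathfrak c$ others. A maximal subfamily of pairwise unrelated members therefore has size $2^{\mathfrak c}$. ∎

Let $P_\nu$ be the contractive projection taking a measure to its absolutely continuous part with respect to $\nu$.

**Lemma 7.3.** *If $\nu,\nu'\in\mathcal N$ are distinct and $B\in\mathcal B(\ell_\infty)$, then $\|P_\nu B^*(r_j\nu')\|\to0$ as $j\to\infty$.*

*Proof.* For a bounded sequence $\phi=(\phi_n)$ in $\ell_\infty^*$, define an operator on $\ell_\infty^*$ by
$$(I_\phi\mu)(x)=\mu\big((\phi_n(x))_n\big).$$
Then $B^*=I_\phi$ for $\phi_n=B^*\delta_n$. By linearity, we may assume that $\phi_n\ge0$ and $\|\phi_n\|\le1$. Put $\theta=I_\phi\nu'$, and fix $0<\varepsilon<1/2$.

Selectivity and Markov's inequality give the following fact.

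> (∗) If $0\le b_1\le b_2\le\cdots$ in $\ell_\infty$ and $\nu'(b_n)\le\varepsilon^2$ for all $n$, then there is a set of $\nu'$-measure at least $1-\varepsilon$ such that $b_n(m)\le\varepsilon$ whenever $n<m$ both lie in it.

*Step 1: truncation.* Put $a_L(n)=\|\phi_n\wedge L\theta\|$. This is at most $1$ and increases with $L$. Choose $t>\varepsilon^{-2}$ such that $\nu'(a_L-a_t)\le\varepsilon^2$ for all $L\ge t$. Put $g_n=\phi_n\wedge t\theta$ and $h_n=\phi_n-g_n$.

Apply (∗) to $b_n=a_{2^nt}-a_t$, obtaining a set $\{n_0<n_1<\cdots\}$. Let $D=\{n_i:i\ge1\}$. Since $n_{i-1}\ge i$,
$$\|h_{n_i}-(\phi_{n_i}-2^it\theta)^+\|=b_i(n_i)\le b_{n_{i-1}}(n_i)\le\varepsilon .$$
By the Hahn decomposition, $(\phi_{n_i}-2^it\theta)^+$ is carried by a Borel set of $\theta$-measure at most $2^{-i}/t$. Approximating this set by a clopen set, we find $E_{n_i}\subseteq\mathbb N$ with
$$\theta(E_{n_i})\le2^{-i}\varepsilon^2,\qquad h_{n_i}(\mathbb N\setminus E_{n_i})\le2\varepsilon .$$

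*Step 2: disjoint supports.* The functions $b'_n(m)=\phi_m\big(\bigcup_{j\in D,\,j\le n}E_j\big)$ satisfy $\nu'(b'_n)\le\sum_{j\in D}\theta(E_j)\le\varepsilon^2$. Apply (∗) to them and intersect the resulting set with $D$. We obtain $D'\subseteq D$ with $\nu'(D')\ge1-2\varepsilon$ such that the disjoint sets
$$F_m=E_m\setminus\bigcup_{j\in D',\,j<m}E_j\qquad(m\in D')$$
satisfy $h_m(\mathbb N\setminus F_m)\le3\varepsilon$.

Let $\kappa_m$ be the restriction of $h_m$ to $\overline{F_m}$ for $m\in D'$, and let $\kappa_m=0$ otherwise. Then $\phi=g+\kappa+\zeta$, where $\zeta_m\ge0$ and $\nu'((\|\zeta_m\|)_m)\le5\varepsilon$.

*Step 3: the three terms.* First, $\|I_\zeta(r_j\nu')\|\le5\varepsilon$ for all $j$.

Next, choose $\pi:\mathbb N\to\mathbb N$ equal to $m$ on each $F_m$. Then $\pi_*(I_\kappa\nu')\le\nu'$. Since $\pi_*\nu\perp\nu'$, it follows that $I_\kappa\nu'\perp\nu$. As $|I_\kappa(r_j\nu')|\le I_\kappa\nu'$, we get $P_\nu I_\kappa(r_j\nu')=0$.

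Finally, $I_g$ maps probabilities into the weakly compact order interval $[0,t\theta]$, so it is weakly compact. The sequence $(r_j\nu')$ is weakly null, and $\ell_\infty^*$ has the Dunford–Pettis property. Hence $\|I_g(r_j\nu')\|\to0$.

Thus $\limsup_j\|P_\nu I_\phi(r_j\nu')\|\le5\varepsilon$, and $\varepsilon$ was arbitrary. ∎

**Proof of Theorem D.** For $\nu\in\mathcal N$, define
$$T_\nu x=(\nu(r_ix))_i,\qquad\Psi^\nu_i(S)=(P_\nu S^*\delta_i)(r_i).$$
By Bessel's inequality, $T_\nu$ maps $\ell_\infty$ into $c_0$. Also, $\|\Psi_i^\nu\|\le1$ and $\Psi_i^\nu(T_\nu)=1$.

Let $\nu'\in\mathcal N\setminus\{\nu\}$ and $A,B\in\mathcal B(\ell_\infty)$. Since $T_{\nu'}$ has range in $c_0$, we can write $T_{\nu'}^*A^*\delta_i=\sum_jc_{ij}r_j\nu'$ with $\sum_j|c_{ij}|\le\|A\|$. So
$$|\Psi_i^\nu(AT_{\nu'}B)|\le\|A\|\sup_j\big|\big(P_\nu B^*(r_j\nu')\big)(r_i)\big| .$$
By Lemma 7.3, the measures on the right form a relatively compact subset of $L_1(\nu)$. The sequence $(r_i)$ is weak\*-null in $L_\infty(\nu)$, so the right side tends to zero as $i\to\infty$.

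Hence $T_\nu$ is not in the closed ideal generated by $\{T_{\nu'}:\nu'\ne\nu\}$. Distinct subsets of $\mathcal N$ therefore generate distinct closed ideals, and there are $2^{2^{\mathfrak c}}$ such subsets. ∎
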